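\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\setlist{nolistsep}

\title{Hamilton decompositions and robustness for sparse expander graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that expanders of logarithmic girth have Hamilton decompositions in every degree $d\ge3$. More precisely, for all $d\ge 3$ and $c>0$ there is $\eps>0$ such that the following holds for large $n$. If a connected $d$-regular graph on $n$ vertices has girth at least $c\log n$ and two-sided spectral gap at least $n^{-\eps}$, then its edges can be partitioned into Hamiltonian cycles and at most one perfect matching. This applies to the Ramanujan graphs of Lubotzky--Phillips--Sarnak and of Morgenstern, and to connected Cayley graphs of logarithmic girth on finite simple groups.

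Moreover, the decomposition is robust. If the edges of such a graph arrive in a random order, then for every $k\le d/2$, with high probability $k$ edge-disjoint Hamiltonian cycles appear at the moment when the minimum degree reaches $2k$.

The proof studies a uniformly random $2$-factor by switching along random alternating cycles.
\end{abstract}

\section{Introduction}
Finding Hamiltonian cycles, and finding as many edge-disjoint ones as the degrees allow, are among the oldest problems in graph theory. A \emph{Hamilton decomposition} of a $d$-regular graph is a partition of its edges into $\lfloor d/2\rfloor$ Hamiltonian cycles and, if $d$ is odd, one perfect matching. For random graphs these problems are well understood. For every fixed $d\ge3$, a random $d$-regular graph is Hamiltonian with high probability by Robinson and Wormald~\cite{RW}, and has a Hamilton decomposition with high probability by Kim and Wormald~\cite{KW}.

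One would like deterministic conditions that explain such results. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose eigenvalues, apart from the largest, have absolute value at most $\lambda$. The basic theorem is due to Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov.

\begin{theorem}[\cite{DMMPS}]\label{thm:DMMPS}
There is a constant $C$ such that every $(n,d,\lambda)$-graph with $d/\lambda\ge C$ is Hamiltonian.
\end{theorem}

Brada\v{c} and Janzer~\cite{BJ} and M\"uyesser~\cite{Muy} showed that a much smaller spectral gap suffices when $d$ is at least polylogarithmic in $n$. K\"uhn and Osthus~\cite{KO} obtained Hamilton decompositions of expanders of linear degree, and approximate decompositions for large $d/\lambda$ were found in~\cite{DKL}.

The \emph{robustness} of these properties, that is, their survival in random subgraphs, was first studied for $(n,d,\lambda)$-graphs by Frieze and Krivelevich~\cite{FK}. Chen, Chen, Han and Zhao~\cite{CCHZ} determined the sharp threshold for Hamiltonicity when $\lambda=o(d)$ and $d=\Omega(\log n)$. The most precise form of the question concerns hitting times. Add the edges of $G$ one at a time in a uniformly random order. Let $\tau_{2k}$ be the first time at which the minimum degree is at least $2k$, and let $\tau_{k\mathrm{HC}}$ be the first time at which there are $k$ edge-disjoint Hamiltonian cycles. Chen, Chen, Im and Wang~\cite{CCIW} proved that $\tau_{k\mathrm{HC}}=\tau_{2k}$ with high probability when $d/\lambda$ is large and $k$ is at most a small constant times $\min\{d,\log n\}$. They point out that for larger $k$ the question becomes a packing problem.

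All of these deterministic results need large degree, since $d/\lambda\ge C$ forces $d$ to be large. We solve the packing problem exactly, in every degree, for expanders of logarithmic girth. Call a connected $d$-regular graph on $n$ vertices a \emph{$(c,\eps)$-expander} if its girth is at least $c\log n$ and every eigenvalue other than $\pm d$ has absolute value at most $(1-n^{-\eps})d$. Bipartite graphs are allowed.

\begin{theorem}\label{thm:main}
For all $d\ge3$ and $c>0$ there is $\eps>0$ such that every sufficiently large $d$-regular $(c,\eps)$-expander has a Hamilton decomposition.
\end{theorem}

In particular, for each fixed degree, all sufficiently large Ramanujan graphs of Lubotzky, Phillips and Sarnak~\cite{LPS} and of Morgenstern~\cite{Mor} have Hamilton decompositions. Since the gap may be polynomially small, for symmetric graphs it can be replaced by a weak bound on the diameter.

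\begin{coro}\label{cor:vt}
For all $d\ge3$ and $c>0$ there is $\eps>0$ such that the following holds for large $n$. Every connected $d$-regular vertex-transitive graph on $n$ vertices with girth at least $c\log n$ and diameter at most $n^\eps$ has a Hamilton decomposition. For Cayley graphs of non-abelian finite simple groups, the assumption on the diameter can be omitted.
\end{coro}

This is a strong form of the Lov\'asz conjecture for these graphs. For example, the Cayley graph of $\mathrm{PSL}_2(p)$ with two random generators has logarithmic girth with high probability~\cite{GHSSV}, so it is the union of two Hamiltonian cycles. Some assumption is needed, as Bryant and Dean~\cite{BD} constructed infinitely many connected vertex-transitive graphs with no Hamilton decomposition.

Our second result determines the hitting time for every possible number of cycles.

\begin{theorem}\label{thm:hit}
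For all $d\ge3$ and $c>0$ there is $\eps>0$ such that, for every $d$-regular $(c,\eps)$-expander and every $1\le k\le d/2$, we have $\tau_{k\mathrm{HC}}=\tau_{2k}$ with high probability.
\end{theorem}

Both theorems follow from an extension theorem. A vertex set $X$ is \emph{$s$-convex} if every path of length at most $s$ with both ends in $X$ lies in $X$. It is \emph{$(\Lambda,s)$-sparse} if every ball of radius $s$ contains at most $\Lambda$ of its vertices. A \emph{precolouring} of $X$ gives each edge meeting $X$ a colour from $\{0,1,\dots,\lfloor d/2\rfloor\}$, so that each vertex of $X$ has exactly two edges of each non-zero colour and $G[X]$ has no monochromatic cycle.

\begin{theorem}\label{thm:ext}
For all $d\ge3$ and $c,\delta>0$ there is $\eps>0$ such that the following holds for large $n$. Let $G$ be a $d$-regular $(c,\eps)$-expander on $n$ vertices, and let $X_0$ be $(\delta\log n)$-convex and $(\log^2n,\frac12\delta\log n)$-sparse. Then every precolouring of $X_0$ extends to a colouring of $E(G)$ in which each non-zero colour forms a Hamiltonian cycle.
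\end{theorem}

In small degree a random vertex subset does not expand, and in a decomposition no edges can be kept in reserve. We therefore work with exact $2$-factors throughout. We first fix a sparse \emph{frame} that can merge all cycles passing through it, and then take a uniformly random $2$-factor $F$ that agrees with the frame. The key observation is that every $2$-factor orients the bipartite double cover of $G$, and that the resulting alternating random walk is doubly stochastic and mixes rapidly. Switching along its closed trajectories shows that the cycles of $F$ behave locally like non-backtracking random walks. As a result, the cycles that miss the frame are isolated enough to be removed simultaneously. For $d=4$ we treat $F$ and its complement together. For $d\ge5$ we show that the complement is again an expander, and use induction.

Some ingredients are adapted from earlier work. The case $t=2$ of Lemma~\ref{lem:gadget} is the comparator of M\"uyesser~\cite{Muy}, which goes back to Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP}. Our chain of switches is a variant of the Hamilton router of Bowtell, Montgomery, M\"uyesser and Pokrovskiy, described in~\cite{Muy}. Disjoint paths were built from random walks and the local lemma by Broder, Frieze and Upfal~\cite{BFU}; see also~\cite{BJ}. Counting by switchings is a standard method for random regular graphs~\cite{Wor}.

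\medskip\noindent\textbf{Organization.}
Section~\ref{sec:pre} contains notation and tools, and states the inductive step. Section~\ref{sec:bridge} studies random walks with prescribed ends, and Section~\ref{sec:frame} builds the frame. In Section~\ref{sec:random} we analyse the random $2$-factor, and in Section~\ref{sec:step} we prove the inductive step. The main results are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:pre}
Logarithms are natural, and we ignore rounding. We write $B(v,s)$ for the ball of radius $s$ around $v$. A \emph{boundary edge} of a set has exactly one end in it. The \emph{rank} of a connected graph $H$ is $e(H)-v(H)+1$. Besides Chernoff's bound, we use the following results.

\begin{lemma}[Local lemma, see~\cite{AS}]\label{lem:LLL}
Consider finitely many events, each determined by some members of a family of independent random variables. Suppose that for each event, the probabilities of the events sharing a variable with it, itself included, sum to at most $1/4$. Then with positive probability no event occurs.
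\end{lemma}

\begin{theorem}[Erd\H{o}s and P\'osa~\cite{EP}]\label{thm:EP}
For every $K$ there is $f(K)$ such that every graph has $K$ vertex-disjoint cycles or a set of at most $f(K)$ vertices meeting all cycles.
\end{theorem}

\begin{theorem}[Petersen, B\"abler, see~\cite{AK}]\label{thm:2f}
Every $2$-edge-connected $d$-regular graph with $d\ge2$ has a $2$-factor.
\end{theorem}

Given a $2$-factor $F$, we call its edges \emph{red} and all other edges \emph{blue}. To \emph{flip} a set of edges is to exchange the two colours on it. A \emph{state} on a vertex set $U$ is a red/blue colouring of the edges meeting $U$ in which each vertex of $U$ has exactly two red edges. We call red an \emph{active} colour, and we also call blue active if $d=4$. Most of the paper is devoted to the following step.

\begin{proposition}\label{prop:step}
For all $d\ge3$ and $c,\delta,\eps'>0$ there is $\eps>0$ such that the following holds for large $n$. Let $G$ and $X_0$ be as in Theorem~\ref{thm:ext}, and let $\sigma_0$ be a state on $X_0$ in which $G[X_0]$ has no cycle of an active colour. Then $\sigma_0$ extends to a $2$-factor for which each active colour forms a Hamiltonian cycle and, if $d\ge5$, the blue graph is a $(c,\eps')$-expander.
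\end{proposition}

Until the end of Section~\ref{sec:step} we work in the setting of this proposition. The letter $C$ and implicit constants depend only on $d$ and $c$. Put
\[
g=\frac{c\log n}{3},\qquad w=\frac{g}{20\log d}-1,\qquad K=\Big\lceil\frac{100}{c}\Big\rceil .
\]
Every cycle has length at least $3g$, so every ball of radius $g$ induces a tree. Deleting a vertex lowers the dimension of the cycle space by less than $d$. Hence Theorem~\ref{thm:EP} gives a constant $K_1$ such that every connected subgraph of $G$ of rank at least $K_1$ has $K$ vertex-disjoint cycles. Put $K_2=50K^2K_1$. We choose, from right to left, positive constant multiples of $\log n$ satisfying
\[
\eps\log n\ll r\ll R\ll R_1\ll R_0\ll \ell_0\ll\ell\ll\rho\ll\rho_1\ll
\min\Big\{\frac{w}{K_2},\frac{\log n}{K_2},\delta\log n,\eps'\log n\Big\}.
\]
Here $a\ll b$ means that $a/b$ is a sufficiently small constant. Finally, set
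\[
T=n^{2\eps},\qquad L=2^{\ell},\qquad N=n/d^{R_0+3},\qquad \theta=d^{-2R_0}.
\]
The hierarchy is mostly used in the form $T^{10}d^{10a}2^{-b/100}=o(1)$ for $a\ll b$.

Let $\widetilde G=G\times K_2^{\circ}$ be the bipartite double cover of $G$, where $K_2^{\circ}$ is a single edge. It is connected unless $G$ is bipartite, in which case it consists of two copies of $G$. The eigenvalue condition says that every function $f$ of mean zero on a component of $\widetilde G$ satisfies
\begin{equation}\label{eq:poincare}
\sum_{xy\in E(\widetilde G)}(f(x)-f(y))^2\ge n^{-\eps}d\,\|f\|^2 ,
\end{equation}
the sum being over that component. It also gives $e(S,V(G)\setminus S)\ge n^{-\eps}d|S|/2$ for $|S|\le n/2$. Both sides of a cut edge would have at least $2^{g-1}$ vertices by the girth condition. So $G$ is $2$-edge-connected and has a $2$-factor.

\begin{lemma}\label{lem:convex}
Let $Y$ be $s$-convex, where $s\le g$.
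\begin{enumerate}[label=\rm(\roman*)]
\item If $x_0x_1\dots$ is a non-backtracking walk with $x_0\in Y$ and $x_1\notin Y$, then $\dist(x_i,Y)=i$ for $i\le s/2$. Two such walks with different first edges do not meet outside $Y$ during their first $s/2$ steps.
\item Let $P$ be a path with no edge in $G[Y]$. If two vertices at distance $t$ along $P$ are both within distance $a$ of $Y$, then $t\le 2a$ or $t>s-2a$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case a counterexample gives a walk of length at most $s$ with both ends in $Y$. This walk lies in a tree. After cancelling its backtracking steps, we obtain a path that still contains a boundary edge in case (i), or an edge of $P$ in case (ii). This contradicts convexity.
\end{proof}

\section{Random bridges}\label{sec:bridge}
We use two kinds of Markov chains. Each state has a \emph{position} in $V(G)$.
\begin{itemize}
\item The \emph{non-backtracking chain} is the non-backtracking random walk on the directed edges of $\widetilde G$. The position of a directed edge is the image of its head in $G$.
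\item The \emph{alternating chain} of a $2$-factor has states $(x,\chi)$, where $x$ is the position and $\chi$ is a colour. From $(x,\chi)$ it picks a uniformly random edge $xy$ of colour $\chi$ and moves to $(y,\bar\chi)$, where $\bar\chi$ is the other colour. Its transitions form an orientation of $\widetilde G$.
\end{itemize}
In both cases the transition matrix $P$ is doubly stochastic, so its transpose defines the \emph{reversed} chain. The positions $x_0,x_1,\dots$ form a non-backtracking walk. The components of $\widetilde G$ divide the states into one or two \emph{classes}, each of size at most $2dn$.

Let $10\le s\le g$. Any two consecutive steps involve a choice between at least two options, and paths of length $s$ are determined by their ends. So, in either direction and from any state, the position after $s$ steps takes each value with probability at most $2^{-s/3}$. By the Markov property, every $(\Lambda,s)$-sparse set $U$ satisfies
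\begin{equation}\label{eq:spread}
\PP[x_i\in U]\le\Lambda2^{-s/3}\qquad\text{for all } i\ge s,
\end{equation}
even if $U$ depends on the first $i-s$ steps. The same holds for the non-backtracking random walk in any regular spanning subgraph of degree at least $3$.

\begin{lemma}\label{lem:mix}
Let $Q=(I+P)/2$ be the lazy version of either chain. If $a$ and $b$ lie in the same class $\mathcal C$ and $t\ge T$, then $Q^t(a,b)=(1\pm1/n)/|\mathcal C|$.
\end{lemma}
\begin{proof}
Let $f$ have mean zero on $\mathcal C$, and put $\mathcal E(f)=\frac12\sum_{a,b}P(a,b)(f(a)-f(b))^2$. We claim that $\mathcal E(f)\ge n^{-\eps}\|f\|^2/C$. For the alternating chain this is immediate from~\eqref{eq:poincare}, as each edge of $\widetilde G$ carries a transition of probability at least $1/d$.

For the non-backtracking chain, let $h(v)$ be the value of $f$ on one fixed edge leaving the vertex $v$ of $\widetilde G$. Since $d\ge3$, the transitions through $v$ connect all directed edges at $v$. Hence the sum of $(f(a)-h(v))^2$ over all $v$ and all directed edges $a$ at $v$ is at most $C\mathcal E(f)$. It follows that $\sum_{uv}(h(u)-h(v))^2\le C\mathcal E(f)$. By~\eqref{eq:poincare}, $h$ is within squared distance $Cn^\eps\mathcal E(f)$ of a constant, and therefore so is $f$. This proves the claim.

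Now $\|Qf\|^2\le\frac12(\|f\|^2+\langle f,Pf\rangle)=\|f\|^2-\frac12\mathcal E(f)$, and the lemma follows since $T=n^{2\eps}$.
\end{proof}

For $a,b$ in the same class, the \emph{bridge} from $a$ to $b$ is obtained by running the lazy chain from $a$ for $3T$ steps, conditioning it to end at $b$, and erasing the idle steps. We denote its positions by $x_0,\dots,x_m$, and call $x_i$ \emph{$s$-inner} if $s\le i\le m-s$.

\begin{lemma}\label{lem:bridge}
Let $10\le s\le g$. Let $\sim$ be a symmetric relation on $V(G)$ in which each vertex is related to at most $\Lambda$ vertices.
\begin{enumerate}[label=\rm(\alph*)]
\item If $U$ is $(\Lambda,s)$-sparse, a bridge has an $s$-inner vertex in $U$ with probability at most $CT\Lambda2^{-s/3}$.
\item With probability at least $1-CT^2\Lambda2^{-s/3}$, whenever $j-i\ge s$ and $x_i\sim x_j$, we have $i<s$ and $j>m-s$.
\item Consider a family of bridges of one chain, such that every ball of radius $s$ contains at most $\Lambda$ of their ends, counted with multiplicity. Suppose that $T^3\Lambda^22^{-s/3}\le1$, and that for each bridge we are given a set of good outcomes of probability at least $1/2$. Then we can choose a good outcome for each bridge so that no two $s$-inner vertices of different bridges are related.
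\end{enumerate}
\end{lemma}
\begin{proof}
Remove one of the three blocks of $T$ lazy steps. By Lemma~\ref{lem:mix}, the law of what remains is at most twice the law of a chain from $a$ together with an independent reversed chain from $b$.

Every vertex of the bridge appears in the first two blocks or in the last two, so (a) follows from~\eqref{eq:spread}. For (b), if $x_i$ and $x_j$ both appear in the first two blocks, or both in the last two, apply~\eqref{eq:spread} to the vertex that is reached later, conditioning on the other. If not, remove the middle block. Unless $i<s$ and $j>m-s$, one of the two vertices is at least $s$ steps from its own end, and we again condition on the other.

For (c), sample the bridges independently, each conditioned to be good. Let $a_k$ be their initial states. For a state $\xi$ and $i\ge s$, applying~\eqref{eq:spread} to the reversed chain from $\xi$ gives $\sum_kP^i(a_k,\xi)\le\Lambda2^{-s/3}$. The same argument applies to the final states. So any given vertex is an $s$-inner vertex of at most $CT\Lambda2^{-s/3}$ bridges in expectation. For each bridge, the probabilities of its conflicts with the other bridges therefore sum to at most $CT^2\Lambda^22^{-s/3}\le1/8$. Now apply Lemma~\ref{lem:LLL}.
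\end{proof}

\begin{lemma}[Connecting lemma]\label{lem:connect}
Let $(R^+,R^-)$ be $(R_0,R_1)$ or $(R_1,R)$. Let $Y$ be $R^+$-convex and $(\Lambda,R^+/2)$-sparse, where $1\le\Lambda\le\log^4n$, and suppose that we are given disjoint pairs of boundary edges of $Y$. Then each pair can be made the first and last edge of a path of length at most $3T+1$ (a cycle, if the two edges share their end in $Y$), so that the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item The interiors of these paths are disjoint from one another and from $Y$.
\item The set $Y'$ formed by $Y$ and the paths is $R^-$-convex and $(\Lambda\log^2n,R^-/2)$-sparse, and $G[Y']$ consists of $G[Y]$ and the paths.
\end{enumerate}
If $G$ is not bipartite, the parity of each path can be prescribed.
\end{lemma}
\begin{proof}
Choose $R^-\ll s\ll R^+$. For each pair take a non-backtracking bridge from the first edge, directed out of $Y$, to the second, directed into $Y$. The choice of lifts to $\widetilde G$ determines the parity. Let $\sim$ mean being at distance at most $R^-$.

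Call a bridge good if no $(R^+/3)$-inner vertex is within distance $2s$ of $Y$, and the conclusion of Lemma~\ref{lem:bridge}(b) holds at scale $s$. By parts (a) and (b) this has probability $1-o(1)$. Choose good outcomes by part (c), at scale $s$.

The \emph{depth} of a vertex on one of the resulting walks is the number of steps to the nearer end; vertices of $Y$ have depth $0$. By goodness and Lemma~\ref{lem:convex}(i),
\[
\dist(x,Y)\ge\min\{\operatorname{depth}(x),2s\}.
\]
Suppose that $x,y\in Y'$ are at distance at most $R^-$. If one of them has depth at most $s$, then both have depth less than $2s$. The corresponding ends are then at distance at most $5s$, so they are joined by a geodesic in $G[Y]$. If both have depth more than $s$, then they lie on the same walk, fewer than $s$ steps apart.

Taking $x=y$ and using Lemma~\ref{lem:convex}(i) gives (i). In general, $x$ and $y$ are joined by a walk of length at most $9s$ in the union of $G[Y]$ and the paths. By the girth condition this union contains the geodesic from $x$ to $y$. This proves convexity and describes $G[Y']$.

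Finally, $Y'$ meets each ball of radius $R^-/2$ in a connected set. This set is either a subpath of one new path, or consists of at most $\Lambda$ vertices of $Y$ with at most $d$ paths of length at most $R^-$ attached to each. Sparseness follows.
\end{proof}

\section{The frame}\label{sec:frame}
\begin{lemma}\label{lem:gadget}
Let $t\in\{1,2\}$, and let $Y$ be an even cycle of length at least $4$ with perfect matchings $M_0,M_1$. One can choose $2t$ \emph{terminals} in $Y$, and pair up the other vertices by new edges called \emph{rungs}, with the following property. For $i=0,1$, the rungs and $M_i$ form $t$ disjoint paths that cover $V(Y)$ and end in the terminals. If $t=2$, these paths pair the terminals differently for $i=0$ and $i=1$.
\end{lemma}
\begin{proof}
Use induction on the length, starting from a cycle of length $2t$ with no rungs (two parallel edges if $t=1$). To add two vertices, take a terminal $a$ and its edge $ab\in M_0$. Replace $ab$ by a path $a,u,u',b$, with $au,u'b\in M_0$ and $uu'\in M_1$. Add the rung $au'$, and let $u$ replace $a$ as a terminal. For $M_0$, the path that began with $a,b$ now begins with $u,a,u',b$. For $M_1$, the path that began with $a$ now begins with $u,u',a$. So both pairings are preserved.
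\end{proof}

Every ball of radius $\rho_1$ has at least $2^{\rho_1}$ vertices, so $|X_0|\le2^{-\rho_1}n\log^2n$. A greedy choice therefore gives a set $Z$ of $2N$ vertices at distance more than $R_0$ from one another and from $X_0$. If $d=3$ we keep only $N$ of them. The set $X_0\cup Z$ is $R_0$-convex and $(\log^2n,R_0/2)$-sparse. We build the frame in two steps.

\medskip\noindent\emph{Step 1: cycles.}
Use Lemma~\ref{lem:connect} to find a cycle through each vertex of $Z$.
\begin{itemize}
\item The first $N$ cycles are even, and are called \emph{red switches}.
\item If $d=4$, the other $N$ cycles are even, and are called \emph{blue switches}.
\item If $d\ge5$, the other $N$ cycles are odd unless $G$ is bipartite, and are called \emph{hubs}.
\end{itemize}
Colour each switch alternately red and blue, and colour each hub blue. Colour the remaining edges at these cycles so that every vertex on them has exactly two red edges. Then each vertex of a switch has exactly one boundary edge of each active colour, and each vertex of a hub has a blue boundary edge. On $X_0$ we use $\sigma_0$.

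\medskip\noindent\emph{Step 2: paths.}
We now list pairs of boundary edges of equal colour, each to be joined by a path of that colour. Let $\chi$ be an active colour. Apply Lemma~\ref{lem:gadget} to every switch, with $t=2$ for the $\chi$-switches and $t=1$ for the others. For each rung, pair the boundary edges of colour $\chi$ at its two ends.

Once these pairs are joined, the $i$th $\chi$-switch gives two paths of colour $\chi$, say from $p_i$ to $q_i$ and from $p_i'$ to $q_i'$. Each other switch gives a single path of colour $\chi$. List these single paths, together with the components of colour $\chi$ in $G[X_0]$, as $S_1,\dots,S_h$. Pair further boundary edges of colour $\chi$ so as to join $q_i$ to $p'_{i+1}$ for each $i<N$, and to concatenate $q_N,S_1,\dots,S_h$. The boundary edges of colour $\chi$ at $p_1,\dots,p_N$ are left unpaired and are called the \emph{entries} of colour $\chi$.

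If $d\ge5$, fix a graph $\Gamma$ on the set of hubs whose maximum degree is bounded above, and whose Laplacian spectral gap is bounded below, by positive absolute constants. For each edge of $\Gamma$, pair two blue boundary edges, one at each of its hubs. Reserve one further blue boundary edge at each hub as a blue \emph{entry}.

Join all pairs by Lemma~\ref{lem:connect}, and colour the remaining edges at the new paths so that each of their vertices has exactly two red edges. We obtain the \emph{frame}: an $R$-convex, $(T,R/2)$-sparse set $X\supseteq X_0$, with a state $\sigma$ on $X$ that extends $\sigma_0$.

\begin{lemma}\label{lem:merge}
Suppose that a $2$-factor extends $\sigma$, and that every cycle of an active colour contains an edge of $G[X]$. Then, by flipping some switches, we can make each active colour a Hamiltonian cycle.
\end{lemma}
\begin{proof}
Let $\chi$ be active. By construction, every cycle of colour $\chi$ contains one of the paths $p_iq_i$ or $p'_iq'_i$. Consider $i=1,\dots,N$ in turn. If the two paths of the $i$th $\chi$-switch lie on different cycles, flip the switch. This changes the pairing of its terminals and so merges the two cycles. Since $q_{i-1}$ is joined to $p'_i$, after step $i$ the first $i$ switches lie on one cycle. At the end there is only one cycle of colour $\chi$.

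If $d=4$, such a flip replaces a path of the other colour by a path with the same ends and the same vertices. So the two colours can be treated one after the other.
\end{proof}

Given a $2$-factor extending $\sigma$ and an active colour $\chi$, a \emph{segment} is a component of the graph formed by the edges of colour $\chi$ that are not in $G[X]$. A segment is either a path with both ends in $X$, or a cycle, which we call a \emph{bad cycle}. A segment may pass through single vertices of $X$, but it ends when it reaches $X$ through an entry. By Lemma~\ref{lem:merge}, our task is to eliminate bad cycles.

\section{Random $2$-factors}\label{sec:random}
\subsection{Switching}
For a state $\tau$, let $\Omega(\tau)$ be the set of $2$-factors extending it. Let $U=X\cup W$. A boundary edge $vu_1$ of $U$, with $v\in U$, is \emph{free} if every non-backtracking walk $v,u_1,u_2,\dots$ satisfies $u_i\notin X$ for $i\le3r$ and $u_i\notin W$ for $i\le\rho$.

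\begin{lemma}[Switching lemma]\label{lem:switch}
Let $|W|\le L^3$. Let $\tau,\tau'$ be states on $U=X\cup W$ that differ on exactly $j$ boundary edges, all of them free. Then $|\Omega(\tau')|\ge(2d)^{-j}|\Omega(\tau)|$. If $j=2$ and the two edges have different colours in $\tau$, then $|\Omega(\tau')|=(1\pm T^{-3})|\Omega(\tau)|$.
\end{lemma}
\begin{proof}
At each vertex of $U$, half of the edges on which $\tau$ and $\tau'$ differ are red in $\tau$. So these edges split into closed alternating trails inside $U$, and $j/2$ alternating trails through $U$ that begin and end with boundary edges. Flipping a closed trail does not change the number of extensions. We may therefore assume that there is a single trail, with end edges $e=vu$ and $e'=v'u'$, where $u,u'\notin U$.

Let $F\in\Omega(\tau)$, and consider its alternating chain. Let $a$ be the state at $u$ whose colour is opposite to that of $e$, and let $b$ be the state at $u'$ with the colour of $e'$. The trail leads from $b$ to $a$, so these states lie in the same class $\mathcal C$. Call a path from $u$ to $u'$ in $G-U$ \emph{suitable} if it is alternating together with $e$ and $e'$. If it has $m_1$ red and $m_2$ blue edges, give it the weight
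\[
\PP[\mathrm{Bin}(3T,1/2)=m_1+m_2]\;2^{-m_1}(d-2)^{-m_2}.
\]
This is the probability that the lazy chain from $a$ traces it in $3T$ steps.

We claim that the bridge from $a$ to $b$ is a suitable path with probability $1-o(T^{-4})$. Its $r$-inner vertices avoid $X$ and its $\rho$-inner vertices avoid $W$, with this probability, by Lemma~\ref{lem:bridge}(a). Its other vertices do so because $e$ and $e'$ are free. By Lemma~\ref{lem:bridge}(b), applied to equality at scale $r$, and by the girth condition, a repeated vertex would have to occur among both the first $r$ and the last $r$ vertices. It would then give a path of length at most $2r$ from $u$ to $u'$ in $G-U$, which is impossible as $e$ is free. This proves the claim. By Lemma~\ref{lem:mix}, the total weight of suitable paths is $(1\pm T^{-4})/|\mathcal C|$ for every $F\in\Omega(\tau)$. The same holds for $\tau'$, with the same value of $|\mathcal C|$.

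Flipping the trail and the path is a bijection between the pairs ($2$-factor, suitable path) for $\tau$ and those for $\tau'$. If $e$ and $e'$ have different colours, then $m_1=m_2$ and the bijection preserves weights. Otherwise $|m_1-m_2|=1$, and it changes weights by a factor between $1/d$ and $d$. Summing the weights proves the lemma.
\end{proof}

All boundary edges of $X$ are free when $W=\emptyset$, by Lemma~\ref{lem:convex}(i). Comparing $\sigma$ with the state of an arbitrary $2$-factor shows that $\Omega(\sigma)\neq\emptyset$. For the rest of this section, $F$ is a uniformly random member of $\Omega(\sigma)$. To \emph{reveal} a vertex is to learn the colours of its edges. After a set $W$ has been revealed, possibly adaptively, $F$ is uniform among the extensions of the observed state on $X\cup W$.

For a colour $\chi$ with at least two edges at each vertex, a \emph{$\chi$-walk} always continues along a uniformly random edge of colour $\chi$ other than the one it has just used. For an active colour it simply follows a cycle. A directed edge $yx$ is \emph{clear of $W$} if $x\notin X\cup W$, and every non-backtracking walk starting with $yx$ avoids $X$ for the next $3r$ steps and avoids $W$ for the next $\rho$ steps.

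\begin{coro}\label{cor:local}
Let $|W|\le2L^2$, and let $yx$ be clear of $W$. Condition on the state on $W$ and on $yx$ having colour $\chi$. Then a $\chi$-walk arriving along $yx$ continues along each of the other edges at $x$ with probability $(1\pm T^{-2})/(d-1)$.
\end{coro}
\begin{proof}
The other edges at $x$ are free boundary edges of $X\cup W\cup\{x\}$. Any two of their possible colourings differ by at most two exchanges of a red and a blue edge. By Lemma~\ref{lem:switch}, all these colourings are equally likely up to a factor $1\pm3T^{-3}$.
\end{proof}

\subsection{Reaching the frame}
\begin{lemma}\label{lem:enter}
Let $\chi$ be a colour that has entries. Let $|W|\le L^2$, and condition on a state on $W$ in which an edge $yx$, with $y\in W$ and $x\notin W$, has colour $\chi$. Suppose that $\dist(x,X)\ge R/5$, and that every non-backtracking walk starting with $yx$ avoids $W$ for the next $\rho_1$ steps. Then, with probability at least $\theta$, the $\chi$-walk starting with $yx$ first meets $X$ through an entry, within $3T$ steps.
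\end{lemma}
\begin{proof}
At least $N/2$ entries of colour $\chi$ are at distance more than $2\rho_1$ from $W\cup\{x\}$. Fix one of them, and take a non-backtracking bridge $x_0,\dots,x_m$ from $yx$ to this entry, directed into $X$. By Lemma~\ref{lem:bridge}, with probability at least $1/2$ the following hold:
\begin{itemize}
\item no $(R/6)$-inner vertex is within distance $4r$ of $X$;
\item no $(\rho_1/2)$-inner vertex is within distance $2\rho$ of $W$;
\item $\dist(x_i,x_j)>2\rho$ whenever $j-i\ge\rho_1/2$.
\end{itemize}
In the last item the exceptional pairs of Lemma~\ref{lem:bridge}(b) cause no problem, because the two ends are far apart. Call such an outcome a \emph{route}. By Lemma~\ref{lem:mix}, the sum of $(d-1)^{-m}$ over the routes to this entry is at least $1/(8dn)$.

Fix a route, and reveal its vertices in order. For $i<m-4r$, the edge by which it arrives at $x_i$ is clear of $W\cup\{x_0,\dots,x_{i-1}\}$. For inner vertices this follows from the three items and the girth condition. Near the start it follows from the assumptions on $yx$, and near the end from Lemma~\ref{lem:convex}(i) and the choice of the entry. By Corollary~\ref{cor:local}, the $\chi$-walk follows the route as far as $x_{m-4r}$ with probability at least $\frac12(d-1)^{-m}$.

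For the same reasons, all boundary edges of $X\cup W\cup\{x_0,\dots,x_{m-1}\}$ at the vertices $x_{m-4r},\dots,x_{m-1}$ are free. These $4r$ vertices have at most $d^{8r}$ possible states. One of them gives colour $\chi$ to the rest of the route, and it differs from any other on at most $4rd$ boundary edges. By Lemma~\ref{lem:switch}, this state has conditional probability at least $d^{-O(r)}$. The walk then completes the route with probability at least $d^{-4r}$.

Different routes give disjoint events. So the total probability is at least $d^{-O(r)}N/n\ge\theta$.
\end{proof}

The next lemma will be used to show that the blue graph expands. When $d\ge5$, call a blue walk \emph{successful} if it first meets $X$ through an entry, within $4T$ steps. Let $p_F(v)$ be the probability, given $F$, that a blue walk from $v$ with a uniformly random first edge is successful.

\begin{lemma}\label{lem:blue}
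Let $d\ge5$. With high probability, $p_F(v)\ge\theta/10$ for all $v$ with $\dist(v,X)\ge R/5$.
\end{lemma}
\begin{proof}
Fix $v$. Run $M=\theta^{-1}\log^2n$ blue walks of length $4T$ from $v$, independently given $F$, revealing each vertex as it is left. Fewer than $L$ vertices are revealed in total.

Consider one walk, and let $W_0$ be the set revealed by the earlier ones. For every $F$, by~\eqref{eq:spread}, with probability at least $1/2$ the walk avoids $X$ up to time $g/2+R/2$, and is at distance more than $\rho_1$ from $W_0$ at both times $g/2$ and $g/2+R/2$. By Lemma~\ref{lem:convex}(ii), at one of these two times it is then at distance at least $R/5$ from $X$. Lemma~\ref{lem:enter} applies at the first such time. So each walk is successful with conditional probability at least $\theta/2$.

By Chernoff's bound, fewer than $M\theta/4$ walks succeed with probability $n^{-\omega(1)}$. If $p_F(v)<\theta/10$, this event has conditional probability at least $1/2$, by Markov's inequality. Hence $\PP[p_F(v)<\theta/10]=n^{-\omega(1)}$, and we take a union bound over $v$.
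\end{proof}

\subsection{Segments create few cycles}
A set is \emph{$k$-tame} if its intersection with every ball of radius $w$ is the union of the vertex sets of at most $k$ paths.

\begin{lemma}\label{lem:window}
Let $W$ be $K_2$-tame with $|W|\le L^2$, and let $P$ be a path of length $g$ with no inner vertex in $W$. Let $I$ be a set of at least $0.9g$ inner vertices of $P$, forming at most $K_2$ subpaths that have no edge in $G[X]$. Condition on any state on $W$. The probability that, at each vertex of $I$, the two edges of $P$ have the same active colour is at most $0.82^g$.
\end{lemma}
\begin{proof}
The vertices within distance $\rho$ of $P$ are covered by $g/w+1$ balls of radius $w$ centred on $P$, and all these balls lie in one tree. In a tree, a path disjoint from the interior of $P$ comes within distance $\rho$ of at most $2\rho+1$ inner vertices of $P$. So at most $(g/w+1)K_2(2\rho+1)\le g/10$ vertices of $I$ are within distance $\rho$ of $W$. By Lemma~\ref{lem:convex}(ii), at most $(2g/R+K_2)(6r+1)\le g/10$ of them are within distance $3r$ of $X$.

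Reveal the remaining vertices of $I$ in order along $P$. There are at least $g/2$ of them. At each one, the incoming edge is clear of everything revealed so far. By Corollary~\ref{cor:local}, the required event at that vertex has conditional probability at most $2/3$. Finally, $(2/3)^{1/2}<0.82$.
\end{proof}

Call a path \emph{short} if its length is at most $3\rho_1$. A \emph{piece} is either a short path or a subpath of a segment of length at most $L$. We call pieces of the second kind \emph{long}, whatever their length.

\begin{lemma}\label{lem:typical}
With high probability, the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item Every long piece meets every ball of radius $w$ in at most $K$ subpaths.
\item Every connected union of at most $5K_1$ pieces has rank less than $K_1$.
\item Every segment has at most $L$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take a shortest long piece $x_0,\dots,x_m$ that visits some ball $B$ of radius $w$ in $K+1$ separate subpaths. Then $\{x_0,\dots,x_{m-1}\}$ is $K$-tame. By the girth condition, consecutive visits are more than $g$ steps apart. There are at most $dn^2(Ld^{w+1})^K$ choices for the edge $x_0x_1$, the ball $B$, and the times and vertices at which the last $K$ visits begin.

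Fix these choices, and follow the segment from $x_0x_1$, revealing its vertices. When we are $g$ steps before one of these visits, the next $g$ steps are determined, since a path of length $g$ is determined by its ends. Either the hypotheses of Lemma~\ref{lem:window} fail at this point, and our choices do not describe a counterexample, or these steps are followed with probability at most $0.82^g$. As $Ld^{w+1}0.82^g\le0.9^g$, the probability that (i) fails is at most $dn^20.9^{gK}=o(1)$.

\smallskip
(ii) Suppose that (i) holds, and let $H$ be a counterexample to (ii). Build $H$ one edge at a time, keeping it connected and keeping the used part of each piece a path. By stopping early, we may assume that $H$ has rank exactly $K_1$. There are at most $10K_1$ ends of pieces, so $H$ has at most $10K_1$ leaves and at most $12K_1$ vertices of degree at least $3$. Cutting at the ends of pieces and the vertices of degree at least $3$ splits every path or cycle in $H$ into at most $22K_1+1$ subpaths of pieces.

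The graph $H$ contains disjoint cycles $C_1,\dots,C_K$. We can order them so that, for $j\ge2$, some path $P_j$ in $H$ joins $C_1\cup\dots\cup C_{j-1}$ to $C_j$ and has no inner vertex on any of these $K$ cycles. Traverse $C_1,P_2,C_2,\dots,P_K,C_K$, starting $C_j$ at the end of $P_j$. Call the last $g$ edges of $C_j$ the $j$th \emph{window}. The traversal consists of at most $50KK_1$ subpaths of pieces. We record the following description of it:
\begin{itemize}
\item the first vertex, and the start of each $P_j$ as a position in the list of visited vertices;
\item for each subpath of a short piece outside the windows, its sequence of steps, using a fixed ordering of the edges at each vertex;
\item for each subpath of a long piece outside the windows, its first step and its length;
\item for each window, the set $I_j$ of positions that are inner vertices of its subpaths of long pieces.
\end{itemize}
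There are at most $n\,d^{O(\rho_1)}\le n^2$ descriptions.

Fix a description and carry it out, revealing only the visited vertices. On reaching the $j$th window we know both of its ends, and hence the window itself. If the description comes from some $H$ as above, then the visited set is $K_2$-tame by (i), has at most $L^2$ vertices, and contains no inner vertex of the window. Moreover, $|I_j|\ge g-O(\rho_1)\ge0.9g$. These conditions depend only on what has been revealed. By Lemma~\ref{lem:window}, the window has the required colours with conditional probability at most $0.82^g$. The total probability is at most $n^20.82^{gK}=o(1)$.

\smallskip
(iii) A \emph{shortcut} of a path $P$ is a short path that has both ends on $P$ and is not contained in $P$. We first show that, with high probability, every long piece of length $\sqrt L$ has a shortcut. Follow a segment from a given directed edge, for as long as the path traced so far has no shortcut. By Lemma~\ref{lem:convex}(ii), within any $R$ steps we reach a vertex at distance at least $R/5$ from $X$. There Lemma~\ref{lem:enter} applies, so the segment ends within the next $3T$ steps with conditional probability at least $\theta$. The probability of continuing for $\sqrt L$ steps is therefore at most $(1-\theta)^{\lfloor\sqrt L/4T\rfloor}=n^{-\omega(1)}$.

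A segment with more than $L$ edges now contains a piece with $K_1$ edge-disjoint subpaths, each of which has a shortcut. Each subpath and its shortcut contain a cycle. This cycle has length at least $3g>3K_1\rho_1$, so it has an edge that lies on none of the $K_1$ shortcuts, and hence on none of the other cycles. Thus the piece and the shortcuts form a connected graph of rank at least $K_1$, contrary to (ii).
\end{proof}

\section{Proof of Proposition~\ref{prop:step}}\label{sec:step}
Fix $F\in\Omega(\sigma)$ satisfying the conclusions of Lemmas~\ref{lem:blue} and~\ref{lem:typical}.

\subsection{Removing the bad cycles}
An \emph{ear} of a segment $P$ is a non-trivial short path that has both ends on $P$, but no edge and no inner vertex on $P$. We call the ends of ears \emph{knots}.

For a vertex $v$, start with the graph $\{v\}$ and, for as long as possible, add at most five pieces so that the graph stays connected and its rank increases. By Lemma~\ref{lem:typical}(ii), this stops at a graph $H_v$ of rank less than $K_1$, made of fewer than $5K_1$ pieces. Adding at most five further pieces, while keeping the graph connected, can only attach trees to $H_v$.

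The \emph{nodes} of $H_v$ are the vertices of its short pieces, the ends of its pieces, and its vertices of degree at least $3$. They are covered by $O(1)$ short paths. At any other vertex, $H_v$ has exactly two edges, and these belong to the same segment. We will use two consequences.
\begin{enumerate}[label=(H\arabic*)]
\item Every knot within distance $3\rho_1$ of $H_v$ is a node of $H_v$. Indeed, the ear and a subpath of its segment form a cycle, which must lie in $H_v$, and this cycle leaves the segment at the knot.
\item Suppose that a short path, a subpath of a segment and another short path lead from $x\in V(H_v)$ to a bad cycle $Q$. Then $H_v$ contains $Q$, and it contains every path from $x$ to $Q$ in the union of these three pieces. Indeed, $Q$ is a union of two pieces.
\end{enumerate}
Distinct bad cycles are edge-disjoint, so $H_v$ contains fewer than $K_1$ of them.

\begin{lemma}\label{lem:start}
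Each bad cycle $Q$ has a vertex $x_Q$ with $\dist(x_Q,X)\ge R/5$ such that the ball $B_Q=B(x_Q,\rho_1+1)$ has the following properties. It contains no knot and meets no other bad cycle. Moreover, no path segment meeting $B_Q$ comes within distance $\rho_1+1$ of another bad cycle.
\end{lemma}
\begin{proof}
Take $v\in V(Q)$, so that $Q\subseteq H_v$. By Lemma~\ref{lem:typical}(i), only $O(\rho_1)<g$ vertices of $Q$ are within distance $3\rho_1$ of a node of $H_v$. By Lemma~\ref{lem:convex}(ii), at least half of the vertices of $Q$ are at distance at least $R/5$ from $X$. Since $|Q|\ge3g$, we can choose $x_Q$ of the second kind and not of the first. By (H1), $B_Q$ contains no knot.

Suppose that one of the other properties fails, because of a bad cycle $Q'$. By (H2), $H_v$ contains $Q'$ and a path from $x_Q$ to $Q'$. This path lies in the union of at most one path segment and two paths of length at most $\rho_1+1$. A path segment has no edge in $Q$. So the path leaves $Q$, or reaches $Q'$, within $2\rho_1+2$ steps. The vertex where this happens has degree at least $3$ in $H_v$, contrary to the choice of $x_Q$.
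\end{proof}

\begin{lemma}\label{lem:alt}
There are alternating cycles $A_Q$ in $G-X$, one for each bad cycle $Q$, such that:
\begin{enumerate}[label=\rm(\roman*)]
\item $A_Q$ contains an edge of $Q$ and meets no other bad cycle;
\item each segment meets at most one of these cycles, and shares at most one edge with it;
\item the set $D$ of all vertices of these cycles is $(T^2,\ell/2)$-sparse.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ have colour $\chi$, and let $x_Qy_Q$ be an edge of $Q$. Take the bridge of the alternating chain from $(x_Q,\bar\chi)$ to $(y_Q,\chi)$, and close it with this edge to obtain $A_Q$. Let $U$ be the union of all segments that meet one of the balls $B(x_{Q'},\rho+1)$. It contains all bad cycles. By (H2), the set $U$ is $(O(Ld^{\rho}),\rho_1)$-sparse, and by (H1) the set of knots is $(O(\rho_1),\rho_1)$-sparse.

Write $x\sim y$ if $x$ and $y$ lie on a common segment or are at distance at most $\ell$. Each vertex is related to $d^{O(\ell)}$ vertices. Call the bridge good if
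\begin{itemize}
\item no $(R/6)$-inner vertex lies in $X$;
\item no $\rho_1$-inner vertex is a knot or lies in $U$;
\item the conclusion of Lemma~\ref{lem:bridge}(b) holds at scale $\rho_1$.
\end{itemize}
By Lemma~\ref{lem:bridge}(a) and (b), this has probability $1-o(1)$. By (H2), every ball of radius $\rho$ contains at most $2K_1$ of the vertices $x_Q,y_Q$. So Lemma~\ref{lem:bridge}(c) gives good outcomes in which no two $\rho$-inner vertices of different bridges are related.

The vertices of $A_Q$ that are not $\rho_1$-inner lie in $B_Q$. Together with Lemma~\ref{lem:start}, goodness therefore shows that $A_Q$ avoids $X$, all knots and all other bad cycles. It also shows that related vertices of $A_Q$ are at most $2\rho_1+1$ steps apart along $A_Q$. By the girth condition, $A_Q$ is a cycle. If two of its vertices lie on a segment $P$, then the short arc between them lies in $P$, since otherwise it contains an ear. As colours alternate, this arc is a single edge. So $A_Q$ shares at most one edge with $P$.

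Now suppose that a segment $P$ meets $A_Q$ at $x$ and $A_{Q'}$ at $x'$, where $Q\ne Q'$. By (i), $P$ is a path. One of the two vertices, say $x'$, is not $\rho$-inner, so it lies in $B(x_{Q'},\rho+1)$. Thus $P\subseteq U$, and hence $x\in B_Q$. This contradicts Lemma~\ref{lem:start}, and proves (ii).

Finally, a ball of radius $\ell/2$ contains $\rho$-inner vertices of at most one of the cycles. By (H2), it contains other vertices of at most $K_1$ of them. Each cycle has at most $3T+1$ vertices, so (iii) holds.
\end{proof}

By (ii) the cycles $A_Q$ are vertex-disjoint. Flip all of them. Consider an active colour, and the edges of that colour outside $G[X]$. The flips cut some path segments into two halves, each of which keeps an end in $X$. They also open each bad cycle of this colour into a path. The new edges join the loose ends in pairs, and they join both ends of an opened bad cycle to halves of path segments. So no cycle is formed.

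The new $2$-factor thus extends $\sigma$ and has no bad cycles. By Lemma~\ref{lem:merge}, flipping some switches makes each active colour a Hamiltonian cycle. No edge meeting $X_0$ has been flipped. This proves Proposition~\ref{prop:step} for $d\le4$.

\subsection{The blue graph expands}
Let $d\ge5$, and let $G'$ be the final blue graph. It is $(d-2)$-regular, has girth at least $c\log n$, and contains the hubs and the paths joining them. At every vertex outside $X\cup D$, the colours are the same as for $F$.

Call a vertex \emph{safe} if it is at distance at least $R/5$ from $X$ and more than $\ell_0$ from $D$. By~\eqref{eq:spread}, a blue walk from a safe vertex meets $D$ within $4T$ steps with probability at most $4T^32^{-\ell_0/3}\le\theta/20$. By Lemma~\ref{lem:blue}, the non-backtracking random walk in $G'$ from a safe vertex is therefore successful with probability at least $\theta/20$.

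Every vertex is within distance $\ell$ of a safe vertex in $G'$. To see this, run a non-backtracking random walk in $G'$. By~\eqref{eq:spread}, with high probability it avoids $X$ between times $\ell/3$ and $\ell/3+R/2$, and is at distance more than $\ell_0$ from $D$ at both of these times. By Lemma~\ref{lem:convex}(ii), one of the two positions is safe.

Let $H=G'$ if $G$ is bipartite, and let $H$ be the bipartite double cover of $G'$ otherwise. In both cases each hub gives a single cycle in $H$, and we choose a representative $z_i$ on it. For a function $f$ on $V(H)$, put $\mathcal D(f)=\sum_{xy\in E(H)}(f(x)-f(y))^2$. Representatives that are adjacent in $\Gamma$ are joined by paths of length $O(T)$, and each edge is used by $O(1)$ of these paths. By the Cauchy--Schwarz inequality and the spectral gap of $\Gamma$, there is a constant $\mu$ with
\begin{equation}\label{eq:hubs}
\sum_i(f(z_i)-\mu)^2\le CT\,\mathcal D(f).
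\end{equation}

Join each $v\in V(H)$ to a random representative $z(v)$ as follows. Go to a safe vertex in at most $\ell$ steps, follow a non-backtracking walk conditioned to be successful, and then go around the hub. This walk has length $O(T)$. Each safe vertex is used by at most $d^{\ell+1}$ vertices $v$. An unconditioned non-backtracking walk from a uniformly random vertex is uniform on the directed edges at every step. So the expected number of times that these walks use any given edge, or end at any given representative, is at most $CTd^{\ell}/\theta$. Together with~\eqref{eq:hubs}, this gives
\[
\sum_v(f(v)-\mu)^2\le2\sum_v\mathbb E\big(f(v)-f(z(v))\big)^2+2\sum_v\mathbb E\big(f(z(v))-\mu\big)^2
\le\frac{CT^2d^{\ell}}{\theta}\,\mathcal D(f)\le\frac{n^{\eps'}}{d}\,\mathcal D(f).
\]
Thus $H$ is connected and satisfies~\eqref{eq:poincare} with $\eps'$ in place of $\eps$. So $G'$ is a $(c,\eps')$-expander, and Proposition~\ref{prop:step} is proved. \qed

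\section{Proofs of the main results}\label{sec:proofs}
\begin{proof}[Proof of Theorems~\ref{thm:ext} and~\ref{thm:main}]
Use induction on $d$, regarding colour $1$ as red and all other colours as blue. For $d=3,4$, Theorem~\ref{thm:ext} is Proposition~\ref{prop:step}. For $d\ge5$, let $\eps'$ be given by the theorem for degree $d-2$, and apply Proposition~\ref{prop:step}. The blue graph is a $(d-2)$-regular $(c,\eps')$-expander. In it, $X_0$ is still convex and sparse, and the remaining colours form a precolouring. So we can apply the induction hypothesis. Theorem~\ref{thm:main} is the case $X_0=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
Clearly $\tau_{k\mathrm{HC}}\ge\tau_{2k}$. If $2k=d$, the result is Theorem~\ref{thm:main}. So assume that $j=d-2k+1\ge2$.

Give the edges independent uniform arrival times in $[0,1]$. Call an edge \emph{late} if it arrives after time $1-q$, where $q=n^{-1/j}\log n$. Considering an independent set of $n/(d+1)$ vertices shows that, with high probability, some vertex has $j$ late edges. Then every edge that is \emph{missing} at time $\tau_{2k}$ is late. For a small constant $\delta'=\delta'(d)>0$, the expected number of balls of radius $\delta'\log n$ containing $j+1$ late edges is at most
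\[
n\,d^{(j+1)(\delta'\log n+2)}q^{j+1}=o(1).
\]
So we may assume that every such ball contains at most $j$ missing edges.

Put $\delta=\min\{\delta',c\}/(100d)$. Start with each missing edge as a separate cluster. While two clusters are within distance $\delta\log n$, merge them together with a shortest path between them. A cluster made from $t\le2j$ missing edges has at most $t(\delta\log n+1)$ edges. It therefore lies in a ball of radius $\delta'\log n$, and so $t\le j$. Hence the final clusters are small induced trees, each containing at most $j$ missing edges. Their union $X_0$ is $(\delta\log n)$-convex and $(\log^2n,\frac12\delta\log n)$-sparse.

For each cluster, we claim that one can select non-missing edges meeting it so that each of its vertices lies in exactly $2k$ selected edges. The edges meeting the cluster form a tree. By the bipartite factor theorem (a form of the max-flow min-cut theorem, see~\cite{AK}), it suffices to check that
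\[
2k|A|\le2k|B|+e'(A,B)
\]
for all subsets $A\ne\emptyset$ and $B$ of opposite sides of the cluster. Here $e'(A,B)$ is the number of non-missing edges from $A$ to vertices outside $B$. If $B=\emptyset$, this follows from the minimum degree condition. Otherwise $e'(A,B)\ge d|A|-(|A|+|B|-1)-j$, and so
\[
2k|B|+e'(A,B)-2k|A|\ge(j-2)|A|+(2k-1)|B|-(j-1)\ge0.
\]
This proves the claim.

Working outwards from a root of each cluster, we now construct a precolouring in which exactly the selected edges receive the colours $1,\dots,k$. This is possible because only one edge at each new vertex has already been coloured. By Theorem~\ref{thm:ext}, the precolouring extends to a Hamilton decomposition. The cycles of colours $1,\dots,k$ contain no missing edge.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vt}]
Let $G$ have diameter $\Delta$. If $G$ is not bipartite, every vertex lies on an odd closed walk of length at most $2\Delta+1$. So each component of $\widetilde G$ is vertex-transitive and has diameter at most $3\Delta+1$. Join each pair of its vertices by a uniformly random geodesic. By transitivity, each vertex, and hence each edge, is used $O(n\Delta)$ times in expectation. The Cauchy--Schwarz inequality now gives~\eqref{eq:poincare} with $\Omega(\Delta^{-2})$ in place of $n^{-\eps}$, and Theorem~\ref{thm:main} applies.

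For the last statement, Breuillard and Tointon~\cite{BT} proved that for every $\eps>0$, every connected Cayley graph of a non-abelian finite simple group of sufficiently large order $n$ has diameter at most $n^\eps$.
\end{proof}

\section{Concluding remark}\label{sec:conc}
We have shown that logarithmic girth and a polynomially small spectral gap force a Hamilton decomposition, and that the only obstruction to packing Hamiltonian cycles in a random subgraph is the minimum degree. Our results do not cover graphs with short cycles, so they complement Theorem~\ref{thm:DMMPS} and the theorem of Kim and Wormald and do not contain them. Logarithmic girth is what allows the union bounds in Lemma~\ref{lem:typical}.

\begin{question}
Let $d\ge4$ and $\gamma>0$. Does every $(n,d,(1-\gamma)d)$-graph whose girth is sufficiently large in terms of $d$ and $\gamma$ have a Hamilton decomposition?
\end{question}

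It would also be interesting to remove expansion from Corollary~\ref{cor:vt} altogether.

\begin{question}
Let $d\ge3$ and $c>0$. Does every sufficiently large connected $d$-regular vertex-transitive graph of girth at least $c\log n$ have a Hamilton decomposition?
\end{question}

\end{document}
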